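\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Rbb}{\mathbb{R}}
\newcommand{\Cbb}{\mathbb{C}}
\newcommand{\Hbb}{\mathbb{H}}
\newcommand{\Zbb}{\mathbb{Z}}
\newcommand{\ks}{\operatorname{ks}}
\renewcommand{\phi}{\varphi}

\theoremstyle{definition}
\newtheorem{df}{Definition}[section]
\theoremstyle{plain}
\newtheorem{thm}[df]{Theorem}
\newtheorem{prp}[df]{Proposition}
\newtheorem{lem}[df]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[df]{Remark}
\numberwithin{equation}{section}

\title[Nonsmoothability outside acyclic submanifolds]{Four-manifolds which are nonsmoothable outside every acyclic submanifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct closed oriented topological four-manifolds which are not the union of a smoothable manifold and an acyclic manifold along a homology sphere. This answers a question of Freedman in the negative. The obstruction comes from the $\Zbb_4$-symmetry of the Seiberg-Witten equations for an odd involution.
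\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Many closed topological 4-manifolds have no smooth structure, but the failure can often be confined to a small part of the manifold. Freedman's classification \cite{Fr} shows that every closed simply connected 4-manifold is obtained from a compact smooth manifold by attaching a contractible manifold along a homology 3-sphere. For an arbitrary fundamental group, F. Quinn proved that a connected 4-manifold is smoothable outside a point (see \cite[Chapter 8]{FQ}).

M. Freedman asked whether every closed topological 4-manifold is a union $Y\cup Z$, where $Y$ is smoothable, $Z$ is acyclic, and $Y\cap Z$ is their common boundary \cite[Problem 4.74]{Ki}. The usual obstructions to smoothing do not decide this. The Kirby-Siebenmann invariant $\ks$ can be carried by $Z$. The theorems of Donaldson and Furuta, which also apply to covering spaces as in \cite{FHMT}, acquire correction terms from the unknown homology sphere $\partial Z$.

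In this paper we show that the answer is no.

\begin{thm}\label{main}
There is a closed oriented topological 4-manifold $M$ with the following properties.
\begin{enumerate}
\item $M$ is homotopy equivalent to a smooth manifold, has the rational homology of $S^1\times S^3$, and has $\ks(M)=1$.
\item Let $m\geq1$ and $n\geq0$. If $Z\subset mM\,\sharp\, nT^4$ is a compact 4-dimensional submanifold with $\Zbb_2$-acyclic components, then the complement of the interior of $Z$ is not smoothable.
\end{enumerate}
\end{thm}

For even $m$ these examples have vanishing Kirby-Siebenmann invariant. The manifold $M$ is a star partner of a smooth manifold, that is, a homotopy equivalent manifold with the opposite Kirby-Siebenmann invariant (cf. \cite{Te}). P. Teichner asked whether certain connected sums of two star partners are smoothable \cite[Problem 4.82]{Ki}, and D. Ruberman and R. Stern found a smooth structure on $*\Rbb P^4\sharp *\Cbb P^2$ \cite{RS}. By Theorem \ref{main} the sum $M\sharp M$ has none. We do not decide the cases of two copies of $*\Rbb P^4$ or of the star partner of the Enriques surface.

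Our method comes from Y. Kato \cite{Ka}. He combined an odd involution on a spin 4-manifold with $j\in Pin(2)$ to obtain an involution $I$ of the Seiberg-Witten equations, and used the $\Zbb_4$-symmetry which remains on the $I$-invariant part. Earlier forms of these equations are due to G. Tian and S. Wang \cite{TiW} and, for free involutions, to N. Nakamura \cite{N}. J. Miyazawa \cite{Mi} introduced the degree of the $I$-invariant monopole map as an invariant; see also J. Kuhrman \cite{Ku}. D. Baraglia \cite{Ba} studied this degree over the torus of $I$-invariant flat connections. We use two points of that torus at which the $\Zbb_4$-symmetry is present. At each point the symmetry gives an orientation in which the degree is $1$ modulo $4$. Hence the two orientations agree, and we identify their difference with a Rochlin invariant.

Section 2 states the obstruction. Section 3 constructs $M$ and deduces Theorem \ref{main}. Section 4 sets up the Seiberg-Witten equations and compares the two orientations. Section 5 proves the theorems of Section 2.

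\section{Main Theorems}

Topological submanifolds are locally flat, and $\sigma$ denotes the signature. Let $X$ be an oriented topological 4-manifold and $\ell\in H^1(X;\Zbb_2)$. We also write $\ell$ for the corresponding flat real line bundle. If $\iota$ is the involution of the associated double cover $\tilde X$ and $I=-\iota^*$, then
\[
H^k(X;\ell)=H^k(\tilde X;\Rbb)^I .
\]
When $X$ is closed we have $\sigma(\tilde X)=2\sigma(X)$, so $H^2(X;\ell)=0$ implies $\sigma(X)=0$.

\begin{df}
An {\it odd structure} on $(X,\ell)$ is a spin structure on $TX\oplus\ell\oplus\ell$.
\end{df}

An odd structure exists if and only if $w_2(X)=\ell^2$. When $X$ is smooth, it gives a spin structure on $\tilde X$ for which $\iota$ is odd in the sense of \cite{Ka}; see Subsection \ref{odd}.

An oriented hypersurface $S\subset X$ over which $\ell$ is trivialized inherits a spin structure from an odd structure. If $S$ is closed, we write $\mu(S)\in\Zbb_{16}$ for its Rochlin invariant. This is the signature of any compact smooth spin 4-manifold with spin boundary $S$.

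The first main theorem says that Rochlin's congruence holds for certain manifolds which need not be spin.

\begin{thm}\label{thm1}
Let $X$ be a closed connected oriented smooth 4-manifold with an odd structure on $(X,\ell)$, and suppose $H^2(X;\ell)=0$. Let $X=X_1\cup_SX_2$ be a decomposition along a closed smooth hypersurface $S=\partial X_1$, possibly disconnected, and let a trivialization of $\ell|_S$ be given. Then
\[
\mu(S)\equiv\sigma(X_1)\pmod{16}.
\]
\end{thm}

The hypothesis on $H^2(X;\ell)$ cannot be dropped, as one sees by taking $X_1$ to be the complement of a ball in the Enriques surface.

The second main theorem concerns topological manifolds.

\begin{thm}\label{thm2}
Let $W=W_1\sharp W_2$ be a connected sum of closed connected oriented topological 4-manifolds, where $W_2=S^4$ is allowed. Suppose $\ell\in H^1(W;\Zbb_2)$ satisfies
\[
w_2(W)=\ell^2,\qquad H^2(W;\ell)=0 .
\]
Suppose also that $W\setminus\operatorname{int}Z$ is smoothable for some compact 4-dimensional submanifold $Z$ with $\Zbb_2$-acyclic components. Then $\ks(W_1)=0$.
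\end{thm}

\section{Examples of nonsmoothable manifolds}

Here we take Theorem \ref{thm2} for granted. We first construct a smooth manifold satisfying its cohomological hypotheses. We then change the Kirby-Siebenmann invariant by surgery on a piece with finite fundamental group.

\subsection{An action of the quaternion group}

Regard $S^2$ as the unit sphere in $\Cbb\times\Rbb$, with poles $p_\pm=(0,\pm1)$. The map $A(z,r)=(iz,-r)$ has order four and reverses orientation. Define orientation preserving isometries of $S^2\times S^2$ by
\[
g(x,y)=(y,A^2x),\qquad h(x,y)=(Ax,A^{-1}y).
\]
Then $g^2=h^2=A^2\times A^2$, and both $hg$ and $g^{-1}h$ send $(x,y)$ to $(Ay,Ax)$. Thus $g$ and $h$ generate a quaternion group $Q$ of order eight.

Every nontrivial subgroup of $Q$ contains $g^2$, whose fixed points are the four points $(p_\pm,p_\pm)$. These form two orbits:
\begin{align*}
&\{(p_+,p_+),(p_-,p_-)\}&&\text{with stabilizer }\langle g\rangle,\\
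&\{(p_+,p_-),(p_-,p_+)\}&&\text{with stabilizer }\langle hg\rangle.
\end{align*}
So the action is pseudofree. Such actions on $S^2\times S^2$ are studied systematically in \cite{Mc}.

Remove open balls of the same small radius around the four points, and let $N$ be the quotient of the remainder by $Q$. It is a compact oriented smooth manifold with $\pi_1(N)=Q$. Its two boundary components $L_1$ and $L_2$ are lens spaces with fundamental groups $\langle g\rangle$ and $\langle hg\rangle$.

Define $\ell,\lambda\in H^1(Q;\Zbb_2)=H^1(N;\Zbb_2)$ by
\[
\ell(g)=1,\quad\ell(h)=0,\qquad\lambda(g)=0,\quad\lambda(h)=1 .
\]
Recall that $H^2(Q;\Zbb_2)\cong\Zbb_2^2$ is spanned by $\ell^2,\ell\lambda,\lambda^2$ with the single relation
\begin{equation}\label{rel}
\ell^2+\ell\lambda+\lambda^2=0 .
\end{equation}
Its three nonzero elements are the squares of the three nonzero classes of degree one.

\begin{lem}\label{lemN}
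We have $w_2(N)=\ell^2\neq0$ and $H^*(N;\ell)=0$. Moreover $N$ has the rational homology of $S^3$.
\end{lem}

\begin{proof}
The action is the restriction of a representation of $Q$ on $(\Cbb\times\Rbb)^2=\Cbb^2\oplus\Rbb^2$. On $\Cbb^2$ the group acts through $SU(2)$, so this summand has $w_1=w_2=0$. On $\Rbb^2$ the element $g$ exchanges the coordinates and $h$ acts by $-1$, so this summand is the sum of the characters $\lambda$ and $\lambda+\ell$. The two outward normal fields of $S^2\times S^2$ are exchanged by $g$ and preserved by $h$, so the normal bundle descends to $\Rbb\oplus\ell$. In degrees at most two we obtain
\[
w(N)(1+\ell)=(1+\lambda)(1+\lambda+\ell).
\]
Hence $w_2(N)=\lambda^2+\ell\lambda=\ell^2$ by \eqref{rel}. This class is nonzero because $H^2(\pi_1(N);\Zbb_2)$ injects into $H^2(N;\Zbb_2)$.

The groups $H^*(N;\Rbb)$ and $H^*(N;\ell)$ are isotypic parts of the real cohomology of the universal cover. Both vanish in degree one. They vanish in degree two because $h$ acts by $-1$ on $H^2(S^2\times S^2;\Rbb)$ and $\ell(h)=0$. In degree three the cohomology of the universal cover is the reduced permutation representation on the four boundary spheres. Its invariant part has dimension one. It does not contain the character $\ell$, since $\ell$ is nontrivial on both stabilizers. Finally $H^0(N;\ell)=0$ since $\ell\neq0$.
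\end{proof}

The isometry $c(x,y)=(x,Ay)$ reverses orientation. It commutes with $h$ and satisfies $cgc^{-1}=(hg)^{-1}$. It therefore descends to an orientation reversing diffeomorphism of $N$ which exchanges $L_1$ and $L_2$. Glue $L_1$ to $L_2$ by this map. The result is a closed oriented smooth manifold $M_0$ with the rational homology of $S^1\times S^3$.

\begin{lem}\label{lemM}
The class $\ell$ extends to $M_0$. Any extension satisfies $w_2(M_0)=\ell^2$ and $H^*(M_0;\ell)=0$.
\end{lem}

\begin{proof}
With $\Zbb_2$ coefficients there is an exact sequence
\[
H^1(M_0)\to H^1(N)\xrightarrow{\ \delta\ }H^1(L_1)\to H^2(M_0)\to H^2(N),
\]
where $\delta$ is the difference of the two restrictions and $H^1(L_1)=\Zbb_2$. The class $\ell$ is nonzero on both $L_1$ and $L_2$, so $\delta\ell=0$ and $\ell$ extends. The class $\lambda$ is zero on $L_1$ and nonzero on $L_2$, so $\delta$ is onto. Thus the last map is injective, and $w_2(M_0)=\ell^2$ follows from Lemma \ref{lemN}.

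Since $H^*(N;\ell)=0$ and $H^*(L_1;\ell)=0$, the same sequence with coefficients in $\ell$ gives $H^*(M_0;\ell)=0$.
\end{proof}

\subsection{Changing the Kirby-Siebenmann invariant}

Consider topological degree one normal maps $N'\to N$ which are homeomorphisms on the boundary. We use four facts from surgery theory.

\begin{enumerate}
\item[(a)] Such a map has invariants $k\in H^2(N,\partial N;\Zbb_2)$ and $s=(\sigma(N')-\sigma(N))/8\in\Zbb$. Every pair $(k,s)$ occurs, and
\[
\ks(N')\equiv s+\langle k^2,[N]\rangle\pmod 2 .
\]
See \cite{KT}.
\item[(b)] If $s=0$, the surgery obstruction is $\kappa_2(x)$. Here $x\in H_2(Q;\Zbb_2)$ is the image of $k\cap[N]$, and
\[
\kappa_2:H_2(Q;\Zbb_2)\to L_4^h(\Zbb[Q])
\]
is a homomorphism which is natural in the group \cite{TaW,HMTW}. The formula is usually stated for closed manifolds mapping to $BQ$. Our case reduces to that one by gluing on the identity map of $-N$.
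\item[(c)] For a finite group, the projective surgery obstruction of a closed oriented problem in a dimension divisible by four is detected by the signature \cite{H}. In particular $\kappa_2$ becomes zero in $L_4^p(\Zbb[Q])$.
\item[(d)] Since $Q$ is finite, a normal map with zero obstruction is normally bordant, relative to the boundary, to a homotopy equivalence \cite[Section 11.3]{FQ}.
\end{enumerate}

\begin{prp}\label{star}
There is a compact topological 4-manifold $N'$ with $\ks(N')=1$ and a homotopy equivalence $N'\to N$ which is a homeomorphism on the boundary.
\end{prp}

\begin{proof}
We first check that $\kappa_2=0$ for $Q$. By (c), its image lies in the kernel $K$ of $L_4^h(\Zbb[Q])\to L_4^p(\Zbb[Q])$. The Rothenberg sequence shows that $K$ is a quotient of a Tate cohomology group of $\tilde K_0(\Zbb[Q])$, and $\tilde K_0(\Zbb[Q])\cong\Zbb_2$ by \cite{Mar}. So $K$ has order at most two, and automorphisms of $Q$ act trivially on it. An automorphism $\tau$ of order three permutes the nonzero elements of $H_2(Q;\Zbb_2)$ cyclically. By naturality,
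\[
\kappa_2(x)=3\kappa_2(x)=\kappa_2(x+\tau_*x+\tau_*^2x)=0 .
\]

Since $w_2(N)\neq0$, Poincar\'e duality and the Wu formula give a class $k$ with $\langle k^2,[N]\rangle=\langle w_2(N)k,[N]\rangle=1$. Take the normal map with invariants $(k,0)$. Its domain has $\ks=1$ by (a), and its obstruction vanishes by (b). Now apply (d), which does not change $\ks$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $M$ be obtained from $N'$ by the boundary identification used for $M_0$. Then $M$ is homotopy equivalent to $M_0$ and $\ks(M)=1$. This gives (1). Stiefel-Whitney classes are homotopy invariant, so Lemma \ref{lemM} gives a class $\ell$ with $w_2(M)=\ell^2$ and $H^*(M;\ell)=0$.

On $T^4$ choose any nonzero $\ell$. Then $\ell^2=0=w_2(T^4)$ and $H^*(T^4;\ell)=0$. These classes define a class $\ell$ on $W=mM\sharp nT^4$ with $w_2(W)=\ell^2$, and the Mayer-Vietoris sequence gives $H^2(W;\ell)=0$. Theorem \ref{thm2} with $W_1=M$ now gives (2).
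\end{proof}

\begin{rem}
For $M$ itself and an acyclic $Z$, one can replace Theorem \ref{thm2} by Manolescu's invariant $\beta$ \cite{Ma}. The double cover of $M\setminus\operatorname{int}Z$ would be a smooth spin cobordism with $b_2=0$ from $-\partial Z$ to $\partial Z$. This forces $\beta(\partial Z)=0$, although $\partial Z$ has nontrivial Rochlin invariant. The proof of Theorem \ref{thm2} uses no Floer theory and puts no restriction on the untwisted intersection form.
\end{rem}

\section{The Seiberg-Witten theory for an odd involution}

\subsection{The $I$-invariant monopole map}\label{odd}

We recall the construction of \cite{Ka} for a free involution, writing it on the quotient as in \cite{N}. Let $X$ be a closed oriented Riemannian 4-manifold with an odd structure on $(X,\ell)$. The inverse image of $SO(4)\times\{\pm1_2\}\subset SO(6)$ in $Spin(6)$ is
\[
G=(Spin(4)\times\langle j\rangle)/\{\pm1\},\qquad\langle j\rangle=\{\pm1,\pm j\}\subset\Hbb .
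\]
Thus the odd structure is a principal $G$-bundle $P\to X$ lifting the frame bundle. The bundle $P\to\tilde X$ is a spin structure, and $j$ acts on it as a lift of $\iota$ with square $-1$.

Write $Spin(4)=Sp(1)\times Sp(1)$, and let $S^\pm$ be the bundles on $X$ associated with the actions
\[
(q_+,q_-,e)\cdot\phi=q_\pm\phi e^{-1}\qquad(\phi\in\Hbb).
\]
Their sections are the $I$-invariant spinors on $\tilde X$. Conjugation by $e$ on $i\Rbb$ and on $U(1)$ defines the bundle $i\ell$ and a bundle of groups $U_\ell$. Sections of these two bundles act on $S^\pm$ by right multiplication. Right multiplication by $j$ is also well defined, and gives a complex structure
\[
J_0\phi=\phi j .
\]

For $a\in i\Omega^1(X;\ell)$ let $D_a:\Gamma(S^+)\to\Gamma(S^-)$ be the Dirac operator of the connection $\phi\mapsto\nabla\phi+\phi a$. Let $q(\phi)\in i\Omega^+(X;\ell)$ be the usual quadratic term, given in a local frame by a multiple of $\phi i\bar\phi$. For a section $u$ of $U_\ell$ we have
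\begin{align}
D_{-a}(\phi j)&=(D_a\phi)j,&q(\phi j)&=-q(\phi),\label{eqj}\\
D_{a-u^{-1}du}(\phi u)&=(D_a\phi)u,&q(\phi u)&=q(\phi).\label{equ}
\end{align}
The operator $D_0$ is complex linear for $J_0$. Its pullback to $\tilde X$ is the spin Dirac operator, so
\begin{equation}\label{index}
\operatorname{index}_{\Cbb}D_0=-\frac{\sigma(X)}8 .
\end{equation}

Let $\mathcal V$ be the $L^2_3$ completion of $id^*\Omega^2(X;\ell)\oplus\Gamma(S^+)$, and let $\mathcal W$ be the $L^2_2$ completion of $i\Omega^+(X;\ell)\oplus\Gamma(S^-)$. For a smooth closed form $b\in i\Omega^1(X;\ell)$ define
\[
SW_b:\mathcal V\to\mathcal W,\qquad SW_b(a,\phi)=(d^+a-q(\phi),\,D_{b+a}\phi).
\]
It differs from $d^+\oplus D_0$ by a continuous map taking bounded sets to relatively compact sets.

\begin{lem}\label{bounded}
The zeros of $SW_{tb}$, $0\leq t\leq1$, form a bounded subset of $\mathcal V$.
\end{lem}

\begin{proof}
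Since $db=0$, a zero pulls back to a solution of the ordinary Seiberg-Witten equations on $\tilde X$, and the standard estimates apply (see \cite{Fu}). The Weitzenb\"ock formula bounds $|\phi|$ in terms of the scalar curvature. Hence $d^+a$ is bounded in $L^\infty$. As $a$ lies in the image of $d^*$, it is bounded in $L^p_1$ for every finite $p$. Elliptic bootstrapping gives an $L^2_3$ bound which is uniform in $t$.
\end{proof}

\subsection{A second $\Zbb_4$-symmetry}\label{second}

Suppose that
\[
X=X_1\cup C\cup X_2,\qquad C=S\times[0,1],
\]
that $\ell$ is trivialized over $C$, and that the metric on $C$ is a product. Let $f:X\to[0,\pi]$ be a smooth function equal to $0$ near $X_1$ and to $\pi$ near $X_2$. Since $\pm1\in U(1)$ are fixed by conjugation, $u=e^{if}$ is a well-defined section of $U_\ell$. Put
\[
b_t=\frac t2u^{-1}du\quad(0\leq t\leq1),\qquad J_1\phi=\phi ju^{-1}.
\]
The forms $b_t$ are closed and supported in $C$. The relation $ju^{-1}=uj$ shows that $J_1^2=-1$. By \eqref{eqj} and \eqref{equ}, for $t=0$ and $t=1$ we have
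\[
D_{b_t-a}(J_t\phi)=J_tD_{b_t+a}\phi,\qquad q(J_t\phi)=-q(\phi).
\]
This proves the following.

\begin{lem}\label{sym}
Let $t\in\{0,1\}$. The operator $D_{b_t}$ is complex linear for $J_t$. The map $SW_{b_t}$ is equivariant for the action of $\Zbb_4$ whose generator acts by $-1$ on forms and by $J_t$ on spinors.
\end{lem}

\subsection{Comparison of orientations}

Consider a path of real Fredholm operators, each of whose endpoints is complex linear for given complex structures. The determinant line bundle of the path has a complex orientation at each end. We define the {\it sign} of the path to be $+1$ if these extend to an orientation over the interval, and $-1$ otherwise. The sign is multiplicative under direct sums. It is unchanged by homotopies which keep the endpoints complex linear.

Let $\eta(X_1,X_2)$ be the sign of the path $D_{b_t}$ with the complex structures $J_0$ and $J_1$.

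\begin{prp}\label{sign}
Let $V$ be a compact smooth spin 4-manifold with spin boundary $S=\partial X_1$. Then
\[
\eta(X_1,X_2)=(-1)^{\sigma(V\cup C\cup X_2)/8}.
\]
\end{prp}

\begin{proof}
We treat two special cases and then use excision.

Suppose first that the trivialization of $\ell|_C$ extends over $X_2$. Then $v_t=e^{itf/2}$ is a section of $U_\ell$. By \eqref{equ}, right multiplication by $v_t$ carries $D_{b_t}$ to $D_0$. Since $v_1^2=u$, we have
\[
(J_1\phi)v_1=\phi jv_1^{-1}=J_0(\phi v_1).
\]
Our path is therefore isomorphic to a constant path with the same complex structure at both ends. So $\eta(X_1,X_2)=1$.

Suppose next that the trivialization extends over $X_1$. We use $v_t=e^{it(f-\pi)/2}$ instead. Now $v_1^2=-u$, so we obtain the constant path $D_0$ with the complex structures $J_0$ and $-J_0$. Conjugating the complex structure multiplies the orientation of the determinant line by $(-1)^{\operatorname{index}_\Cbb D_0}$. By \eqref{index}, $\eta(X_1,X_2)=(-1)^{\sigma(X)/8}$.

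Now let $X'=X_1'\cup C\cup X_2'$ be a second manifold with the same data on $C$. We claim that
\begin{equation}\label{exc}
\eta(X_1,X_2)\,\eta(X_1',X_2')=\eta(X_1,X_2')\,\eta(X_1',X_2).
\end{equation}
We use the familiar rotation along the necks (cf. \cite{Bau}). Define an isomorphism $\Psi$ from the spinors on $X\sqcup X'$ to the spinors on
\[
(X_1\cup C\cup X_2')\sqcup(X_1'\cup C\cup X_2).
\]
It is the identity over $X_1$, $X_1'$ and $X_2'$, and it is $-1$ over $X_2$. Over the two copies of $C$ it is
\[
(\phi,\phi')\mapsto\Bigl(\phi\cos\frac f2+\phi'\sin\frac f2,\ -\phi\sin\frac f2+\phi'\cos\frac f2\Bigr).
\]
The coefficients are real and $u$ is the same on both copies of $C$, so $\Psi$ commutes with $J_0$ and $J_1$. After conjugation by $\Psi$, the two paths of Dirac operators differ by operators of order zero. The linear homotopy between them consists of Fredholm operators and keeps the endpoints complex linear. This proves \eqref{exc}.

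Take $X_1'=V$ and $X_2'=-V$, with $\ell$ trivial on both. The first case gives $\eta(V,-V)=\eta(X_1,-V)=1$. Thus $\eta(X_1,X_2)=\eta(V,X_2)$, which is computed by the second case.
\end{proof}

\section{Proof of Main Theorems}

\subsection{Equivariant degree}

For a map of a Hilbert space of the form identity plus compact, with bounded zero set, we write $\deg$ for its Leray-Schauder degree on a large ball. We need a standard congruence.

\begin{lem}\label{degree}
Let a generator of $\Zbb_4$ act on a real Hilbert space $E=E_0\oplus E_1$ by $-1$ on $E_0$ and by a complex structure on $E_1$. Let $\Phi:E\to E$ be an equivariant map of the form identity plus compact, with bounded zero set. If $\Phi$ is the identity on $E_0$, then $\deg\Phi\equiv1\pmod4$.
\end{lem}

\begin{proof}
We may assume that the inner product is invariant. Let $p$ be the orthogonal projection onto a sufficiently large invariant finite dimensional subspace $E_0'\oplus E_1'$. Then $\deg\Phi$ is the degree of $\Phi'=\mathrm{id}+p(\Phi-\mathrm{id})$ on a large ball in this subspace. The map $\Phi'$ is equivariant and is the identity on $E_0'$. Using an invariant cutoff function, we change it to the identity near the origin and keep these two properties.

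The other zeros in the ball form a compact set disjoint from $E_0'$. The action is free outside $E_0'$, so a small equivariant perturbation makes these zeros nondegenerate. They then lie in orbits of four points. The Jacobians at the points of one orbit are conjugate, so these points have the same sign. The origin contributes $+1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}

Insert a collar $C$ along $S$ and use the notation of Subsection \ref{second}. Since $H^2(X;\ell)=0$, the operator $d^+$ is an isomorphism from the form part of $\mathcal V$ to that of $\mathcal W$. Also $\sigma(X)=0$, so every $D_{b_t}$ has index zero by \eqref{index}.

For $t=0,1$ choose an isomorphism $B_t$ which is complex linear for $J_t$ and differs from $D_{b_t}$ by an operator of finite rank. Put $\Lambda_t=d^+\oplus B_t$. The map $\Lambda_t^{-1}SW_{b_t}$ has the form identity plus compact, and it fixes every $(a,0)$. Lemmas \ref{bounded}, \ref{sym} and \ref{degree} give
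\begin{equation}\label{mod4}
\deg(\Lambda_0^{-1}SW_{b_0})\equiv\deg(\Lambda_1^{-1}SW_{b_1})\equiv1\pmod4 .
\end{equation}
By Lemma \ref{bounded}, homotopy invariance and the product formula for the degree,
\begin{align*}
\deg(\Lambda_0^{-1}SW_{b_0})&=\deg(\Lambda_0^{-1}SW_{b_1})\\
&=\deg(B_0^{-1}B_1)\,\deg(\Lambda_1^{-1}SW_{b_1}).
\end{align*}
The degree of the linear isomorphism $B_0^{-1}B_1$ is $\pm1$. By \eqref{mod4} it is $+1$.

This degree is $\eta(X_1,X_2)$. Indeed the path $D_{b_t}$ is linearly homotopic to the segment from $B_0$ to $B_1$, through Fredholm paths with complex linear endpoints. At an invertible complex linear operator, the complex orientation of the determinant line is the canonical one. After a generic perturbation of the segment, both its sign and $\deg(B_0^{-1}B_1)$ equal $(-1)^r$, where $r$ is the number of noninvertible operators on it.

Proposition \ref{sign} now gives $\sigma(V)+\sigma(X_2)\equiv0\pmod{16}$. Since $\sigma(X_1)+\sigma(X_2)=\sigma(X)=0$, we conclude that
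\[
\mu(S)\equiv\sigma(V)\equiv\sigma(X_1)\pmod{16}. \qed
\]

\subsection{Proof of Theorem \ref{thm2}}

The Kirby-Siebenmann invariant is additive under gluing along closed 3-manifolds, and it vanishes on smooth manifolds and on boundaries. For a closed topological spin 4-manifold it equals $\sigma/8$ modulo $2$ (see \cite[Section 10.2]{FQ} and \cite{FNOP}). Hence a compact topological spin 4-manifold $V'$ satisfies
\begin{equation}\label{rochlin}
\sigma(V')\equiv\mu(\partial V')+8\ks(V')\pmod{16}.
\end{equation}

Fix an odd structure on $(W,\ell)$ and a smooth structure on $Y=W\setminus\operatorname{int}Z$. If $Z$ is empty, replace it by a smooth ball. Each component of $Z$ is rationally acyclic and its boundary is a connected rational homology sphere. In particular $Y$ is connected. The class $\ell$ is trivial on $Z$, so $H^k(W,Y;\ell)=0$ for $k=2,3$. Thus $H^2(Y;\ell)=0$.

Let $X=Y\cup(-Y)$ be the double, with the doubled class $\ell$ and the doubled odd structure. Since $H^1(\partial Y;\Rbb)=0$, the Mayer-Vietoris sequence gives $H^2(X;\ell)=0$. We will apply Theorem \ref{thm1} to a hypersurface in $X$ which is spin bordant to the sphere of the connected sum.

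Let $W_1^\circ\subset W$ be $W_1$ with an open ball removed. The class $\ell$ is trivial near the sphere $\partial W_1^\circ$. As in Subsection \ref{second}, choose a continuous section $u_0$ of $U_\ell$ over $W$ which passes from $1$ to $-1$ across a collar of this sphere, so that
\[
\{\operatorname{Re}u_0\geq0\}=W_1^\circ .
\]
Since $\ell|_Z$ is trivial and $H^1(Z;\Zbb)=0$, the section $u_0$ is homotopic to a section $u_1$ which equals $-1$ near $Z$. We may take $u_1$ to be smooth on $Y$, with $0$ a regular value of $\operatorname{Re}u_1$. Put
\[
X_1=\{\operatorname{Re}u_1\geq0\}\subset\operatorname{int}Y,\qquad S=\partial X_1 .
\]
On $S$ the section $u_1$ is a unit section of $i\ell$, so it trivializes $\ell|_S$. Theorem \ref{thm1} for $X_1\subset X$ gives
\begin{equation}\label{apply}
\mu(S)\equiv\sigma(X_1)\pmod{16}.
\end{equation}

Regard the homotopy from $u_0$ to $u_1$ as a section $\hat u$ over $W\times[0,1]$. By topological transversality \cite[Section 9.5]{FQ}, applied relative to the boundary, we may assume that $T=\{\operatorname{Re}\hat u=0\}$ is a bicollared 4-manifold along which $\operatorname{Re}\hat u$ changes sign. It is a cobordism from $S^3$ to $S$. The section $\hat u$ trivializes $\ell|_T$, so $T$ has a spin structure extending that of $S$. Let $V'=B^4\cup T$, oriented so that $\partial V'=S$.

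The 5-manifold $\{\operatorname{Re}\hat u\geq0\}$ has boundary $X_1\cup_S-(T\cup W_1^\circ)$. The signature and the Kirby-Siebenmann invariant of this boundary vanish. Moreover $X_1$ is smooth, and $\sigma(W_1)=0$ because $H^2(W_1;\ell)$ is a summand of $H^2(W;\ell)=0$. It follows that
\[
\sigma(V')=\sigma(X_1),\qquad\ks(V')=\ks(W_1).
\]
Substituting these in \eqref{rochlin} and using \eqref{apply}, we obtain $\ks(W_1)=0$. \qed

\end{document}
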